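\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,mathrsfs}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}\newcommand{\fe}{\mathfrak e}\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}\newcommand{\fk}{\mathfrak k}\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\fr}{\mathfrak r}\newcommand{\fA}{\mathfrak A}\newcommand{\fB}{\mathfrak B}
\newcommand{\fD}{\mathfrak D}\newcommand{\fP}{\mathfrak P}
\newcommand{\OO}{\mathscr O}\newcommand{\CK}{\mathscr C(K)}\newcommand{\PP}{\mathbf P^1}
\newcommand{\ep}{\varepsilon}\newcommand{\hgt}{\mathrm{ht}}
\renewcommand{\Re}{\mathrm{Re}\,}

\begin{document}

\title{Mordell--Weil growth over Hilbert class fields of CM fields\\ and a large sieve in the level}
\author{Claude}
\date{Autonomous unpublished manuscript}
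\maketitle

\begin{abstract}
Let $f$ be a Hilbert newform with even weights and trivial character over any totally real field. Let $K$ be a CM extension whose discriminant, of norm $D$, is prime to the level, and over which $f$ has root number $-1$. We show that $\gg D^{2/21-\ep}$ class group twists of $f$ have nonzero central derivative, and we deduce the same lower bound for Mordell--Weil ranks over the Hilbert class field of $K$. The previous exponent was $1/64$. The main tool is an optimal large sieve inequality for newforms of varying level.
\end{abstract}

\section{Introduction and statement of results}

Let $A$ be a modular abelian variety of $\mathrm{GL}_2$-type over a totally real field $F$, and let $K/F$ be a CM extension whose relative discriminant has norm $D$. When the root number over $K$ is $-1$, one expects the rank of $A$ over the Hilbert class field $H_K$ to be $\gg D^{1/2-\ep}$. More precisely, Burungale and Tian [BT, Conjecture 1.1] predict that this many class group twists have a simple central zero. The following lower bounds are known.
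\begin{itemize}
\item For $F=\mathbf Q$, Templier [Te1], [Te2] obtained $D^{\delta}$ with $\delta=1/1057$, after conditional work of Michel and Venkatesh [MV1].
\item For $F$ of class number one, Hansen [Ha] proved a lower bound for the first moment of the central derivatives and deduced $D^\delta$ with an unspecified $\delta>0$. For general $F$, the count tends to infinity [BT].
\item The exponent $\delta$ in these arguments is the saving in a subconvex bound for Rankin--Selberg L-functions. The bound of Humphries and Yang [HY] allows any $\delta<1/64$.
\end{itemize}

Let $F$ be totally real of degree $d$, with any class number. Let $f$ be a holomorphic Hilbert newform over $F$ with even weights, trivial central character and conductor $\fn_f$; it may have CM. For a CM quadratic extension $K/F$, write $\eta$ for its quadratic character, $\fD$ for its relative discriminant and $D$ for the norm of $\fD$. Let $\CK$ be the group of class group characters of $K$ which are trivial on ideals coming from $F$. If $F$ has class number one, these are all the class group characters. Each $\chi\in\CK$ induces an automorphic representation $\theta_\chi$ of $\mathrm{GL}_2/F$ with central character $\eta$. Implied constants depend on $F$, $f$ and $\ep$, and $D$ is always large.

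\medskip
\textbf{Theorem 1.1.} \emph{Suppose that $\fD$ is prime to $\fn_f$ and that $\ep(f)\ep(f\otimes\eta)=-1$. Then}
\[
\#\{\chi\in\CK:\ L'(\tfrac12,f\otimes\theta_\chi)\ne0\}\gg D^{2/21-\ep}.
\]

\textbf{Corollary 1.2.} \emph{Suppose also that $f$ has parallel weight two, and let $A/F$ be a simple abelian variety of $\mathrm{GL}_2$-type attached to $f$. Then $\operatorname{rank}A(H_K)\gg\dim A\cdot D^{2/21-\ep}$.}
\medskip

This is about six times the previous exponent. It still falls well short of the conjectured $1/2$, which we do not prove. We use the recent zero-free half-plane for Hecke L-functions [O], [Liu]. It enters only through Lemma 2.1.

Theorem 1.1 comes from comparing the first moment with the eighth.

\medskip
\textbf{Theorem 1.3.} \emph{For every CM extension $K/F$ and $j=0,1$,}
\[
\sum_{\chi\in\CK}|L^{(j)}(\tfrac12,f\otimes\theta_\chi)|^8\ll D^{10/3+\ep}.
\]
\emph{In particular $L^{(j)}(\frac12,f\otimes\theta_\chi)\ll D^{1/2-1/12+\ep}$.}
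\medskip

The proof starts, as in [Mi], [MV2] and [HY], from an amplified second moment of $L(s,f\otimes g)$ over forms $g$ of character $\eta$. An amplifier of length $P$ leads to the central values $L(\frac12,\sigma\otimes\eta)$ of newforms $\sigma$ of level about $P^2$. The papers just cited apply a subconvex bound to each of these values, and this forces $P$ to be very small. We instead average over all the levels at once, which permits $P=D^{1/3}$. The averaging rests on the next theorem. For a cuspidal representation $\sigma$ of $\mathrm{PGL}_2/F$, let $\lambda_\sigma(\fm)$ be the coefficients of $L(s,\sigma)$, and let $T_\sigma$ be one plus the sum of the absolute values of its archimedean Casimir eigenvalues. We write $|\fm|$ for the absolute norm of an ideal.

\medskip
\textbf{Theorem 1.4.} \emph{Let $Q,T,N\ge1$. Let $\sigma$ run over the cuspidal representations of $\mathrm{PGL}_2/F$ with $T_\sigma\le T$ and conductor of norm at most $Q$. For all complex numbers $\alpha_\fm$,}
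\[
\sum_\sigma\Big|\sum_{|\fm|\le N}\alpha_\fm\lambda_\sigma(\fm)\Big|^2\ll T^{O(1)}(QN)^\ep(Q^2+N)\sum_\fm|\alpha_\fm|^2.
\]

The family has about $Q^2$ members, so this is optimal in $Q$ and $N$. Young [Yo] proved the analogue for Eisenstein series over $\mathbf Q$, which amounts to a large sieve for rational numbers. We prove such an inequality on $\PP(F)$, for arbitrary twisted heights, and transfer it to cusp forms by unfolding. The strategy on $\PP(F)$, a recursion which alternates a functional equation with a switch to complementary divisors, is Young's, and has its origin in [HB].

Section 2 collects background. Section 3 evaluates the first moment and reduces Theorems 1.1 and 1.3 to Proposition 3.3. Section 4 deduces that proposition from Theorem 1.4, which is proved in Section 5.

\section{Background and lemmas}

\subsection{Automorphic forms and primes}

Write $\OO$ and $\mathbf A$ for the integers and adeles of $F$. Put $G=\mathrm{PGL}_2$, $[G]=G(F)\backslash G(\mathbf A)$ and $a(y)=\mathrm{diag}(y,1)$. Let $B$ be the upper triangular subgroup, $U=\prod U_v$ the standard maximal compact subgroup, and $U_0(\fa)$ the usual congruence subgroup. Let $\pi$ be the representation generated by $f$. Let $S$ consist of the real places and the primes dividing $2\fn_f$ or the different of $F$. We use the following facts.
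\begin{itemize}
\item[(A1)] Cuspidal representations of $\mathrm{GL}_2/F$ satisfy the Ramanujan conjecture up to the exponent $\vartheta=7/64$ [BB]. The representation $\pi$ is tempered [Bl]. If it has no CM, it obeys the Sato--Tate law [BGG].
\item[(A2)] Let $\sigma$ be cuspidal of analytic conductor $C$. Suppose that the Whittaker function of $\phi\in\sigma$ is $W$ at a fixed finite set of places, and the normalized newvector elsewhere. Then $\|\phi\|=C^{o(1)}\|W\|$, where $\|W\|$ is the Kirillov norm. This is the Rankin--Selberg formula together with $L(1,\mathrm{ad}\,\sigma)=C^{o(1)}$; see [MV2, \S2.2] and [BH].
\item[(A3)] Local Whittaker functions satisfy $W(a(y))\ll|y|^{1/2-\vartheta-\ep}$ times a Sobolev norm of $W$. A cuspidal function on $[G]$ is bounded by any negative power of the height, times an adelic Sobolev norm. See [MV2, \S\S2.4, 3.2].
\end{itemize}

The main theorem of [Liu], which extends [O] to all number fields, gives a zero-free half-plane for Hecke L-functions of finite order characters. We need the following form of it: there is $b_0<1$ such that these L-functions, over fields of degree at most $2d$, have no zeros in $\Re s>b_0$.

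\medskip
\textbf{Lemma 2.1.} \emph{We have $L(1,\eta)^{\pm1}\ll\log\log D$ and $\frac{L'}{L}(1,\eta)\ll\log\log D$. For fixed $\Re s>b_0$ we have $L(s,\eta)\ll(D|s|)^\ep$. Let $P=D^{1/3}$, and let $\mathscr P$ be the set of primes $\fp$ of $F$ which split in $K$ and satisfy $P<|\fp|\le2P$. Then for each $\chi\in\CK$ the Hecke eigenvalues $\lambda_\chi(\fp)\in[-2,2]$ of $\theta_\chi$ satisfy}
\[
\sum_{\fp\in\mathscr P}\lambda_\chi(\fp)^2\gg P/\log P.
\]

\emph{Proof.} By the explicit formula, the prime number theorems for $\eta$ and for the class group characters of $K$ hold with error $O(x^{b_0}\log^2Dx)$. The sums over primes for $\log L(1,\eta)$ and $\frac{L'}{L}(1,\eta)$ may therefore be truncated at a power of $\log D$. The bound for $L(s,\eta)$ is Littlewood's argument [IK, Ch.~5]. Finally, $\lambda_\chi(\fp)^2=\sum_{\fP\mid\fp}(1+\chi^2(\fP))$ for split $\fp$. \hfill$\square$

\medskip
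The class number formula gives $|\CK|\asymp D^{1/2}L(1,\eta)$.

\subsection{Heights on the projective line}

For $g\in\mathrm{GL}_2(\mathbf A)$ and $x\in\PP(F)$, represented by a row vector, put
\[
h(x)=h_g(x)=\|xg\|^2/|\det g|.
\]
Here $\|\cdot\|$ is the product of the Euclidean norms at the real places and the maximum norms at the finite places. The height of $g$ is $\hgt(g)=\max_x h_g(x)^{-1}$.

The vector $xg$ determines a point $\bar x\in\PP(\widehat\OO)$ and angles $\beta_v(x)\in\mathbf R/\pi\mathbf Z$ for $v\mid\infty$. For $x\ne x'$, let $\fr(x,x')$ be the ideal whose divisors are the moduli to which $\bar x\equiv\bar x'$. The product formula for $\det(x;x')$ reads
\begin{equation}\label{prod}
|\fr(x,x')|=\sqrt{h(x)h(x')}\prod_{v\mid\infty}|\sin(\beta_v(x)-\beta_v(x'))|.
\end{equation}
The left side is at least one. Hence, uniformly in $g$,
\begin{equation}\label{count}
h(x)h(x')\ge1\quad(x\ne x'),\qquad \#\{x:h(x)\le N\}\ll1+N.
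\end{equation}

Call an integral ideal of $K$ \emph{primitive} if no proper ideal of $\OO$ divides it.

\medskip
\textbf{Lemma 2.2.} \emph{Each class of $\mathrm{Cl}_K/\mathrm{Cl}_F$ contains $\ll1+X/\sqrt D$ primitive ideals of norm at most $X$. A primitive ideal $\ne\OO_K$ in the trivial class has norm $\gg D$.}

\emph{Proof.} A fractional ideal $\mathfrak M$ of $K$ is a Euclidean $\OO$-lattice of rank two, and so defines some $g$. Every primitive ideal in the class of $\mathfrak M^{-1}$ has the form $\fA_x=(x\cap\mathfrak M)\mathfrak M^{-1}$ for an $F$-line $x\subset K$. Comparing covolumes gives $h_g(x)\asymp|\fA_x|/\sqrt D$. Now apply \eqref{count}. \hfill$\square$

\section{Reduction to an analytic problem}

\subsection{The first moment}

Hansen [Ha] evaluates the first moment with a power saving when $F$ has class number one and $f$ has no CM. We need only the leading term. For this it is enough to estimate the off-diagonal terms in absolute value, in the spirit of [EMS].

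\medskip
\textbf{Proposition 3.1.} \emph{Under the hypotheses of Theorem 1.1 there is $c_f>0$ such that}
\[
\frac1{|\CK|}\sum_{\chi\in\CK}L'(\tfrac12,f\otimes\theta_\chi)\sim c_f\,L^{(\fn_f)}(1,\eta)\log D.
\]

\emph{Proof.} We have
\[
L(s,f\otimes\theta_\chi)=L^{(\fn_f)}(2s,\eta)\sum_{\fA\subset\OO_K}\chi(\fA)\lambda_f(N_{K/F}\fA)|\fA|^{-s}.
\]
The gamma factor $\gamma(s)$, the conductor $C^2\asymp D^2$ and the sign $-1$ are independent of $\chi$. Thus
\[
L'(\tfrac12,f\otimes\theta_\chi)=\frac1{\pi i}\int_{(2)}L(\tfrac12+u,f\otimes\theta_\chi)\,C^u\frac{\gamma(\frac12+u)}{\gamma(\frac12)}\frac{du}{u^2}.
\]
Averaging over $\chi$ retains the ideals $\fc\fA$ with $\fc\subset\OO$ and $\fA$ primitive in the trivial class.

The terms with $\fA=\OO_K$ give $L^{(\fn_f)}(1+2u,\eta)\mathscr D(1+2u)$, where $\mathscr D(w)=\sum\lambda_f(\fc^2)|\fc|^{-w}$. Up to finitely many Euler factors $\mathscr D(w)$ is $L(w,\mathrm{ad}\,\pi)/\zeta_F(2w)$, and $\mathscr D(1)>0$. Move the contour slightly to the left of $u=0$. By Lemma 2.1 we obtain the stated main term, with $c_f=2\mathscr D(1)$. It is $\gg\log D/\log\log D$.

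It remains to show that the other terms are $O((\log D)^{4/5})$. Call a prime $\fp$ of $F$, and any prime above it, \emph{good} if $|\lambda_f(\fp)|\le1$. The primes which are not good have density $\frac23-\frac{\sqrt3}{2\pi}$ if $f$ has no CM, and $\frac13$ if it has CM. Both numbers are less than $\frac25$. Let $\fA'$ be obtained from $\fA$ by removing the good primes which divide it exactly once. With $\tau$ the divisor function, temperedness gives $|\lambda_f(\fc^2N_{K/F}\fA)|\le\tau(\fc^3)\tau(\fA')$. So the remaining terms are
\begin{equation}\label{off}
\ll D^2\sum_{\fA\ne\OO_K}\tau(\fA')|\fA|^{-5/2}.
\end{equation}

If $|\fA|\le X$, then $\tau(\fA')$ is at most twice the number of $\fB\mid\fA'$ with $|\fB|\le\sqrt X$. For such $\fB$ we have $\fB^*\mid\fA$, where $\fB^*$ is $\fB$ times the good primes dividing $\fB$ exactly once. For $X\gg D$, Lemma 2.2 now gives
\[
\sum_{|\fA|\le X}\tau(\fA')\ll\sum_{\substack{\fB\text{ primitive}\\|\fB|\le\sqrt X}}\Big(1+\frac X{|\fB^*|\sqrt D}\Big)\ll|\CK|\sqrt{\frac XD}+\frac X{\sqrt D}\prod_{\substack{|\fp|\le X\\\fp\text{ not good}}}\Big(1+\frac2{|\fp|}\Big).
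\]
The product is $\ll(\log X)^{4/5}$. Only norms $\gg D$ occur in \eqref{off}, so dyadic summation bounds \eqref{off} by $O(L(1,\eta)+(\log D)^{4/5})$. \hfill$\square$

\subsection{The eighth moment}

From now on $K$ is any CM extension. Until the end of Section 4, put $\kappa=1/\log D$ and $s=\frac12+\kappa+it$ with $|t|\le1$. Define
\[
\mathsf f(g)=|\det g|^s\int_{\mathbf A^\times}\Phi((0,z)g)\eta(z)|z|^{2s}d^\times z,\qquad E(g)=\sum_{\gamma\in B(F)\backslash G(F)}\mathsf f(\gamma g),
\]
by analytic continuation in $s$, as in [J]. For $\fp\notin S$ we take $\Phi_\fp=1_{\OO_\fp^2}$ if $\fp\nmid\fD$, and
\[
\Phi_\fp(c,c')=|\fp|^{1/2}\,1_\fp(c)\,\eta_\fp(c')1_{\OO_\fp^\times}(c')\quad\text{if }\fp\mid\fD.
\]
In the second case $\eta_\fp$ has conductor $\fp$, and $\mathsf f_\fp(k)=|\fp|^{1/2}\eta_\fp(k_{22})1_{U_0(\fp)}(k)$ for $k\in U_\fp$. The product of these primes has norm $\asymp D$.

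Let $\Phi_S$ be factorizable and $U$-finite. Let $\varphi\in\pi$ be a factorizable vector which is spherical outside $S$ and is a weight vector at the real places. Put $\Psi=\varphi E$. This is a square-integrable function with central character $\eta$. If $\chi^2\ne1$ then $\theta_\chi$ is cuspidal, and we write $\Psi_\chi$ for the projection of $\Psi$ to it.

\medskip
\textbf{Lemma 3.2.} \emph{There is a finite list of pairs $(\varphi,\Phi_S)$, depending only on $f$, with the following property. For every $K$, $t$ and $\chi\in\CK$ with $\chi^2\ne1$, one of the pairs gives}
\[
\|\Psi_\chi\|\gg D^{-1/2-\ep}|L(s,f\otimes\theta_\chi)|.
\]

\emph{Proof.} The space $\theta_\chi$ is stable under complex conjugation. Unfold $\int\varphi\phi E$, where $\phi\in\theta_\chi$ is new outside $S$. The local integral at $\fp\notin S$ is $L_\fp(s,f\otimes\theta_\chi)$ if $\fp\nmid\fD$. If $\fp\mid\fD$, it is this factor times $|\fp|^{1/2}/(|\fp|+1)$.

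At $v\in S$ there are finitely many possibilities for $K_v$, and $(\chi_v,s)$ lies in a compact set. The local Rankin--Selberg integrals converge absolutely there by temperedness, and are continuous in $(\chi_v,s)$. At each point, some choice of data makes the integral nonzero [J]. By compactness, finitely many choices give a uniform lower bound. The finite Euler factors at $S$ are bounded, and $\|\phi\|\ll D^\ep$ by (A2). \hfill$\square$

\medskip
Let $P$ and $\mathscr P$ be as in Lemma 2.1. For $\fp\in\mathscr P$, let $T_\fp$ be the self-adjoint Hecke operator which has eigenvalue $\lambda_\chi(\fp)$ on $\theta_\chi$. The following estimate is proved in Section 4.

\medskip
\textbf{Proposition 3.3.} \emph{For fixed $(\varphi,\Phi_S)$,}
\[
\Big(\sum_{\fp,\fq\in\mathscr P}|\langle T_\fp\Psi,T_\fq\Psi\rangle|^{4/3}\Big)^{3/4}\ll PD^\ep.
\]

\emph{Proof of Theorem 1.3.} Fix a pair from the list. Let $\Sigma$ be a set of $R\ge1$ characters with $\chi^2\ne1$ and $\|\Psi_\chi\|\ge V$. Put
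\[
v_\chi=(\lambda_\chi(\fp))_{\fp\in\mathscr P},\qquad m(\fp,\fq)=\sum_{\chi\in\Sigma}\lambda_\chi(\fp)\lambda_\chi(\fq).
\]
We have $\theta_\chi=\theta_{\chi'}$ only when $\chi'=\chi^{\pm1}$. So Bessel's inequality gives
\[
\sum_{\fp,\fq}m(\fp,\fq)\langle T_\fp\Psi,T_\fq\Psi\rangle=\sum_{\chi\in\Sigma}\Big\|\sum_\fp\lambda_\chi(\fp)T_\fp\Psi\Big\|^2\ge\frac{V^2}2\sum_{\chi,\chi'\in\Sigma}\langle v_\chi,v_{\chi'}\rangle^2=\frac{V^2}2\|m\|_2^2.
\]
Since $|m|\le4R$, we have $\|m\|_4\ll R^{1/2}\|m\|_2^{1/2}$. H\"older's inequality and Proposition 3.3 therefore give $V^2\|m\|_2^{3/2}\ll R^{1/2}PD^\ep$. The terms $\chi=\chi'$ and Lemma 2.1 show that $\|m\|_2\gg R^{1/2}P/\log P$. Hence
\[
RV^8\ll P^{-2}D^\ep=D^{-2/3+\ep}.
\]
Summing dyadically over $V$ and using Lemma 3.2, we get
\begin{equation}\label{eighth}
\sum_\chi|L(s,f\otimes\theta_\chi)|^8\ll D^{10/3+\ep},
\end{equation}
at first with the sum restricted to $\chi^2\ne1$.

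There are $O(D^\ep)$ characters with $\chi^2=1$. For each of them the L-function is a product of two quadratic twists of $f$, by characters whose conductors multiply to $\fD$. The Burgess bound [Ya, Theorem A] and the Phragm\'en--Lindel\"of principle bound this product by $D^{3/8+\ep}$. So \eqref{eighth} holds with the sum over all of $\CK$.

Finally, for $j=0,1$,
\[
L^{(j)}(\tfrac12,f\otimes\theta_\chi)=\frac1{2\pi i}\oint L(\tfrac12+w,f\otimes\theta_\chi)\,D^{w^2}\frac{dw}{w^{j+1}},
\]
where the contour is the rectangle with corners $\pm\kappa\pm i$. The horizontal sides contribute $O(1)$ by the convexity bound. On the vertical sides we apply \eqref{eighth} and the functional equation. \hfill$\square$

\medskip
\emph{Proof of Theorem 1.1 and Corollary 1.2.} Let $r$ be the number of nonzero central derivatives. Proposition 3.1, H\"older's inequality and Theorem 1.3 give
\[
D^{1/2-\ep}\ll\sum_\chi L'(\tfrac12,f\otimes\theta_\chi)\ll r^{7/8}D^{5/12+\ep},
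\]
so $r\gg D^{2/21-\ep}$.

In weight two, the field $M=\mathrm{End}(A)\otimes\mathbf Q$ has degree $\dim A$, and $f$ determines an embedding $M\to\mathbf C$. By the Gross--Zagier formula [YZZ, Theorems 1.2 and 1.3], each $\chi$ with nonzero central derivative occurs in $A(H_K)\otimes_M\mathbf C$. So $A(H_K)\otimes\mathbf Q$ has dimension at least $r$ over $M$. \hfill$\square$

\section{Correlations of Hecke translates}

In this section we deduce Proposition 3.3 from Theorem 1.4.

The Maass--Selberg relation [GJ] has no cross terms here, because $\eta\ne1$. For $H\ge1$ it gives
\begin{equation}\label{MS}
\int_{\hgt\le H}|E|^2\ll\kappa^{-1}H^{2\kappa}\int_U|\mathsf f|^2\ll H^{2\kappa}\log^3D.
\end{equation}
Since $\varphi$ decays rapidly, $\|\Psi\|\ll D^\ep$. The theta integral which continues $E$ also gives the crude bound $E\ll(D\,\hgt)^{O(1)}$.

Let $\fb$ be a product of at most two distinct primes of $\mathscr P$. Let $a_\fb$ denote right translation by $\prod_{\fp\mid\fb}a(\varpi_\fp^{-1})$, and put
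\[
X_\fb=(a_\fb\varphi)\overline\varphi,\qquad Y_\fb=(a_\fb E)\overline E.
\]
These are functions on $[G]$, invariant under $U_0(\fb)$ at the primes dividing $\fb$. We have
\begin{equation}\label{XY}
|\langle T_\fp\Psi,T_\fq\Psi\rangle|\asymp P\,\Big|\int X_{\fp\fq}Y_{\fp\fq}\Big|\qquad(\fp\ne\fq).
\end{equation}

For $\fb\ne\OO$, let $\mathscr F(\fb)$ be the set of cuspidal $\sigma$ on $G$ which are unramified twists of Steinberg at each prime of $\fb$, and to which $X_\fb$ has nonzero projection. Write $\phi_\sigma$ for this projection and $t_\sigma$ for its norm.

The function $X_\fb$ is fixed by $\mathrm{SO}(2)^d$, and by a fixed open subgroup at the finite places of $S$. It is spherical outside $S\fb$. So each $\sigma\in\mathscr F(\fb)$ has conductor of norm $O(|\fb|)$, and its vectors with these invariance properties form a space $\sigma^0$ of bounded dimension. Each archimedean derivative of $X_\fb$ is bounded uniformly in $\fb$, so
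\begin{equation}\label{bessel}
\sum_{\sigma\in\mathscr F(\fb)}T_\sigma^Jt_\sigma^2\ll_J1\qquad\text{for every }J.
\end{equation}

\textbf{Lemma 4.1.} \emph{For $\sigma\in\mathscr F(\fb)$, put}
\[
L_1=|L(\tfrac12+2\kappa,\sigma)|,\quad L_2=|L(\tfrac12-2it,\sigma\otimes\eta)|,\quad L_3=|L(\tfrac12,\sigma\otimes\pi\otimes\pi)|.
\]
\emph{Then}
\[
t_\sigma^2\ll D^\ep T_\sigma^{O(1)}\frac{L_3}{|\fb|},\qquad\int\phi_\sigma Y_\fb\ll D^\ep T_\sigma^{O(1)}\frac{t_\sigma L_1L_2}{\sqrt{D|\fb|}}.
\]

\emph{Proof.} Let $\phi$ run through an orthonormal basis of pure tensors in $\sigma^0$. By Ichino's formula [Ich], $|\langle X_\fb,\phi\rangle|^2$ is $\ll L_3/L(1,\mathrm{ad}\,\sigma)$ times the product, over the places in $S$ or dividing $\fb$, of the integrals of the three normalized matrix coefficients.

At $v\in S$ the integrand is $\ll\Xi^{3-2\vartheta}$, where $\Xi$ is Harish-Chandra's function, so the integral is $O(1)$. At $\fp\mid\fb$, put $p=|\fp|$. There are at most four Iwahori double cosets of each length $n$, and each has volume $p^n/(p+1)$. On such a coset the Steinberg coefficient has modulus $p^{-n}$. The other two coefficients are $\ll(n+1)\min(1,p^{(1-n)/2})$, since both ends of the base edge of the tree are moved a distance at least $n-1$. So the integral is $O(1/p)$. This proves the first bound.

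For the second bound, the Atkin--Lehner involution shows that $\int\phi_\sigma Y_\fb=\pm\int\phi_\sigma E\,\overline{a_\fb E}$. We unfold the last factor. The local integrals are $\int W_\sigma W_E\,\overline{a_\fb\mathsf f}$, where $W_\sigma$ and $W_E$ are the Whittaker functions.
\begin{itemize}
\item At an unramified prime we get the Euler factor of $L(s+\bar s-\frac12,\sigma)L(\bar s-s+\frac12,\sigma\otimes\eta)$.
\item At $\fp\mid\fD$ outside $S$, the function $W_E$ is a newvector. Its value at $1$ is $p^{1/2-2s}$ times a Gauss sum of modulus $p^{1/2}$. The integral is $\frac{p^{1/2}}{p+1}W_E(1)L_\fp(s+\bar s-\frac12,\sigma)$.
\item At $\fp\mid\fb$, we have $a_\fp\mathsf f=p^{-s}\mathsf f+(p^s-p^{-s})1_{U_0(\fp)}\mathsf f$ on $U_\fp$. The first term contributes zero, because $\sigma_\fp$ has no spherical vector. The second gives $\frac{p^{\bar s}-p^{-\bar s}}{p+1}$ times bounded Euler factors, which is $O(p^{-1/2})$.
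\item By (A2) and (A3), the places in $S$ contribute $\ll D^\ep T_\sigma^{O(1)}t_\sigma$.
\end{itemize}
Multiplying these gives the claim. \hfill$\square$

\medskip
\textbf{Lemma 4.2.} \emph{Let $1\le Q,T\le D$. Let $\sigma$ run over the members with $T_\sigma\le T$ of the sets $\mathscr F(\fb)$ with $|\fb|\le Q$. Then}
\[
\sum_\sigma(L_1^8+L_3^2)\ll D^\ep T^{O(1)}Q^2,\qquad\sum_\sigma L_2^2\ll D^\ep T^{O(1)}(Q^2+Q^{1/2}D).
\]

\emph{Proof.} Each summand has the form $|L(w,\sigma\otimes\rho)|^2$ with $\Re w=\frac12+O(\kappa)$. Here $\rho$ is $1^{\boxplus4}$, $1\boxplus\mathrm{ad}\,\pi$ or $\eta$. These $\rho$ are tempered and unramified at $\fb$, so the L-functions are entire. The square roots of their analytic conductors are at most $T^{O(1)}$ times $Q^2$, $Q^2$ and $Q^{1/2}D$ respectively. Let $N$ be $D^\ep$ times this bound.

Truncate the approximate functional equation [IK, Theorem 5.3] at $N$, and write its weight functions as Mellin integrals on the line of real part $\ep$. This bounds $|L(w,\sigma\otimes\rho)|$, up to a negligible error and a factor $D^\ep$, by an average of the moduli of partial sums of length $N$. These partial sums are taken at points of real part at least $\frac12$, and the averaging measure does not depend on $\sigma$.

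Cauchy's identity for Schur functions gives
\[
L^S(w,\sigma\otimes\rho)=\sum_{(\fc,\fb)=1}\sum_\fm\frac{\lambda_\sigma(\fm)A_\rho(\fm,\fc)}{(|\fm||\fc|^2)^w},
\]
where $A_\rho(\fm,\fc)\ll|\fm\fc|^\ep$ is independent of $\sigma$. The series for the Euler factors at $S$ converge absolutely and uniformly, since $\vartheta<\frac12$. The sum over $\fc$ costs a logarithm. Now apply Theorem 1.4 to the sum over $\fm$. \hfill$\square$

\medskip
Define
\[
\mathscr B(\fb)=|\fb|^{1/2}\sum_{\sigma\in\mathscr F(\fb)}\Big|\int\phi_\sigma Y_\fb\Big|.
\]
The terms with $T_\sigma>D^\ep$ are negligible, by \eqref{bessel} and the convexity bound. For the other terms, Lemma 4.1 and H\"older's inequality give
\[
\mathscr B(\fb)\ll D^{-1/2+\ep}\Big(\sum t_\sigma^2\Big)^{1/4}\Big(\sum t_\sigma^4\Big)^{1/8}\Big(\sum L_1^8\Big)^{1/8}\Big(\sum L_2^2\Big)^{1/2}.
\]
The first sum is $O(1)$. Now let $\fb$ vary with $|\fb|\asymp Q\ll D^{2/3}$. By Lemmas 4.1 and 4.2, the other three sums add up over $\fb$ to at most $D^\ep$, $D^\ep Q^2$ and $D^{1+\ep}Q^{1/2}$. Since $\frac18+\frac18+\frac12=\frac34$, H\"older's inequality in $\fb$ gives
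\begin{equation}\label{Bbound}
\Big(\sum_{|\fb|\asymp Q}\mathscr B(\fb)^{4/3}\Big)^{3/4}\ll D^\ep Q^{1/2}.
\end{equation}

It remains to treat the part of $X_{\fp\fq}$ which is not new.

\medskip
\textbf{Lemma 4.3.} \emph{For distinct $\fp,\fq\in\mathscr P$,}
\[
\langle T_\fp\Psi,T_\fq\Psi\rangle\ll\mathscr B(\fp\fq)+P^{-1/2}\big(\mathscr B(\fp)+\mathscr B(\fq)\big)+P^{-1+2\vartheta}D^\ep.
\]

\emph{Proof.} Let $e_\fp$ and $e'_\fp$ denote averaging over $U_\fp$ and over $a_\fp U_\fp a_\fp^{-1}$. On $U_\fp$-invariant functions put $M_\fp=e_\fp a_\fp=\frac{|\fp|^{1/2}}{|\fp|+1}T_\fp$. On such functions $e'_\fp=a_\fp M_\fp$. The operator $M_\fp$ does not increase sup-norms. Its eigenvalues $c_\fp$ on $\varphi$ and $c'_\fp$ on $E$ are $O(P^{-1/2})$, and $c_\fp$ is real. By (A1), its $L^2$ norm on the orthogonal complement of the one-dimensional representations is $O(P^{\vartheta-1/2})$. For central character $\eta$ there are no one-dimensional representations, since $\eta$ is odd at infinity.

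Let $X^0_\fb$ be the projection of $X_\fb$ to this complement. On the complement define
\[
R_\fp=c_\fp(1+a_\fp)(1+M_\fp)^{-1}.
\]
For $\fp\nmid\fb$ we have $e_\fp X_{\fp\fb}=c_\fp X_\fb$ and $e'_\fp X_{\fp\fb}=c_\fp a_\fp X_\fb$. It follows that $X^0_{\fp\fb}-R_\fp X^0_\fb$ is killed by both $e_\fp$ and $e'_\fp$. So this difference is the component of $X_{\fp\fb}$ which is a twist of Steinberg at $\fp$, and it is cuspidal. Writing $N_\fb=\sum_{\sigma\in\mathscr F(\fb)}\phi_\sigma$, we obtain
\begin{equation}\label{decomp}
X_{\fp\fq}=N_{\fp\fq}+R_\fp N_\fq+R_\fq N_\fp+X^{\rm old},\qquad X^{\rm old}=R_\fp R_\fq X^0_\OO+c_\fp c_\fq(X_\OO-X^0_\OO).
\end{equation}

The first term contributes $O(\mathscr B(\fp\fq))$ to \eqref{XY}. For the second,
\[
\int(R_\fp N_\fq)Y_{\fp\fq}=c_\fp(c'_\fp+\overline{c'_\fp})\int\big((1+M_\fp)^{-1}N_\fq\big)Y_\fq\ll P^{-3/2}\mathscr B(\fq).
\]
The third term is symmetric.

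By (A3) and the first equation in \eqref{decomp}, we have $X^{\rm old}\ll_JD^{O_J(1)}\hgt^{-J}$ for each $J$. So in $\int X^{\rm old}Y_{\fp\fq}$ we may replace $E$ by $E_0=E\cdot1_{\hgt\le D^c}$, where $c$ is a large constant, with an error $O(1/D)$. By \eqref{MS}, $\|E_0\|_2\ll D^\ep$. Also $\|E_0\|_\infty\ll D^{O(1)}$.

The second equation in \eqref{decomp} has the form $X^{\rm old}=c_\fp c_\fq\sum_{\fd\mid\fp\fq}a_\fd u_\fd$, with each $u_\fd$ spherical at $\fp$ and $\fq$. Expand $(1+M_\fp)^{-1}$ and $(1+M_\fq)^{-1}$ in geometric series. For any $J$, this writes $u_\fd$ as the sum of a function of sup-norm $O_J(1)$ and a function of $L^2$ norm $O_J(D^{-J})$. Hence, with $M_\fd$ defined multiplicatively,
\[
\int(a_\fd u_\fd)(a_{\fp\fq}E_0)\overline{E_0}=\int u_\fd\,(M_{\fp\fq/\fd}E_0)\,\overline{M_\fd E_0}\ll P^{-1+2\vartheta}D^\ep.
\]
Since $Pc_\fp c_\fq\ll1$, the lemma follows. \hfill$\square$

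\medskip
\emph{Proof of Proposition 3.3.} By \eqref{Bbound}, the three terms of Lemma 4.3 have $\ell^{4/3}$ norms over $(\fp,\fq)$ at most $D^\ep$ times $P$, $P^{3/4}$ and $P^{1/2+2\vartheta}$. The diagonal entries are $\ll P^{2\vartheta}\|\Psi\|^2$, so they contribute $\ll D^\ep P^{3/4+2\vartheta}$. This is acceptable because $\vartheta<\frac18$. \hfill$\square$

\section{A large sieve inequality}

\subsection{The projective line}

Give $\PP(\widehat\OO)$ its invariant probability measure, and put $\iota(\fa)=\#\PP(\OO/\fa)$. Let $\mathscr H_\fa$ be the space of functions on $\PP(\OO/\fa)$ which sum to zero on each fibre of $\PP(\OO/\fa)\to\PP(\OO/\fa\fp^{-1})$, for every $\fp\mid\fa$. These spaces are mutually orthogonal. Their reproducing kernels $\Pi_\fa$ are positive semidefinite, and
\begin{equation}\label{kernel}
\sum_{\fb\mid\fa}\Pi_\fb(u,u')=\iota(\fa)1_{u\equiv u'\,(\fa)}.
\end{equation}
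For $Q\ge1$ and $N>0$, let $\Delta(Q,N)$ be the least constant such that
\[
\sum_{h_g(x)\le N}\Big|\sum_{|\fa|\le Q}\nu_\fa(\bar x)\Big|^2\le\Delta(Q,N)\sum_\fa\|\nu_\fa\|^2
\]
for all $g\in\mathrm{GL}_2(\mathbf A)$ and all $\nu_\fa\in\mathscr H_\fa$. By duality, it is also the supremum over $g$ of the norm of the matrix $\sum_{|\fa|\le Q}\Pi_\fa(\bar x,\bar x')$, indexed by the points with $h_g\le N$.

\medskip
\textbf{Proposition 5.1.} \emph{We have $\Delta(Q,N)\ll(Q+N)^\ep(Q^2+N)$.}
\medskip

The freedom to change $g$ gives the following estimates.

\medskip
\textbf{Lemma 5.2.} (i) \emph{If each $\beta_v(x)$ is confined to an arc of length $\delta_v$, then $\Delta(Q,N)$ may be replaced by $\Delta(Q,2^dN\prod\delta_v)$.}

(ii) \emph{We have $\Delta(Q,1)\ll Q^2$, and $\Delta(Q,ZN)\ll Z\Delta(Q,N)$ for $Z\ge1$.}

(iii) \emph{Let $\fc$ and $\fk$ be coprime, and let $w\in\PP(\OO/\fc)$. If $\fb$ runs over multiples of $\fk$ which are prime to $\fc$ and have norm at most $Q$, then}
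\[
\sum_{\substack{h(x)\le N\\\bar x\equiv w\,(\fc)}}\Big|\sum_\fb\nu_\fb(\bar x)\Big|^2\le\iota(\fk)\,\Delta\Big(\frac Q{|\fk|},\frac N{|\fc\fk|}\Big)\sum_\fb\|\nu_\fb\|^2.
\]

\emph{Proof.} For (i), rotate the arc to be centred at $0$ and multiply $g_v$ by $\mathrm{diag}(\delta_v^{1/2},\delta_v^{-1/2})$. On the arc, this multiplies $h$ by at most $2\delta_v$. The first part of (ii) follows from \eqref{count} and $\Pi_\fa(u,u)\le|\fa|$. For the second part, cut the circle at one real place into $O(Z)$ arcs and rescale at that place.

There is a similar rescaling at the finite places. For $u\in\PP(\OO/\fm)$, let $\fe(x,u)$ be the smallest divisor $\fe$ of $\fm$ such that $\bar x\equiv u$ modulo $\fm/\fe$. At each $\fp^j\|\fm$, move $u$ to $(0:1)$ by an element of $U_\fp$ and then multiply $g$ by $a(\varpi_\fp^{-j})$. The resulting $g'$ satisfies
\begin{equation}\label{rescale}
h_{g'}(x)=h_g(x)\,|\fe(x,u)|^2/|\fm|.
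\end{equation}

For (iii), split the sum according to the class of $\bar x$ modulo $\fk$, and apply this with $\fm=\fc\fk$. At $\fp\mid\fk$ the residue disc becomes $\OO_\fp\subset\PP(\OO_\fp)$. Extend the restriction of $\nu_\fb$ from this disc to $\PP(\OO_\fp)$, by zero if $\fp\mid\fb/\fk$ and as a constant otherwise. The result lies in $\mathscr H_{\fb/\fk}$. Its squared norms, summed over the classes modulo $\fk$, are at most $\iota(\fk)\|\nu_\fb\|^2$. \hfill$\square$

\medskip
For $\gamma\ge0$, let $\mathrm H(\gamma)$ be the statement that $\Delta(Q,N)\ll(Q+N)^\ep(N+Q^{2+\gamma})$ for all $Q$ and $N$. The next lemma is proved by switching to complementary divisors.

\medskip
\textbf{Lemma 5.3.} \emph{Assume $\mathrm H(\gamma)$. Then $\Delta(Q,Q^2/Z)\ll Q^{2+\ep}(1+Q^\gamma Z^{-1-\gamma})$ for $Z\ge1$.}

\emph{Proof.} Put $Q_0=2Q/Z$. At the cost of a logarithm, we may restrict to points with $H/2<h(x)\le H$, where $1\le H\le Q^2/Z$. By $\mathrm H(\gamma)$, the moduli of norm at most $Q_0$ contribute $\ll Q^\ep(Q^2+Q_0^{2+\gamma})$, which is acceptable.

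Fix a smooth $\omega\ge0$ supported in $[\frac12,2^{d+1}]$ and equal to $1$ on $[1,2^d]$. Put
\[
W(\fb)=\sum_{\fb\mid\fd}\frac{\omega(|\fd|/Q)}{\iota(\fd)},\qquad W^*(\fb,r)=\sum_{\fb\mid\fd}\frac{\omega(r/(Q|\fd|))}{\iota(\fd)}.
\]
Taking $\fd=2^j\fb$ shows that $W(\fb)\gg Q^{-1-\ep}$ for $|\fb|\le Q$. By positivity, it is therefore enough to show that $\mathscr K=\sum_{|\fb|>Q_0}W(\fb)\Pi_\fb$ has norm $\ll Q^\ep(Q+Q_0^{1+\gamma})$.

The diagonal entries of $\mathscr K$ are $O(Q)$ by \eqref{kernel}. For $x\ne x'$, put $\fr=\fr(x,x')$ and $r=|\fr|\le H$. Two applications of \eqref{kernel} give
\[
\sum_\fb W(\fb)\Pi_\fb(\bar x,\bar x')=\sum_{\fd\mid\fr}\omega\Big(\frac{|\fd|}Q\Big)=\sum_{\fd\mid\fr}\omega\Big(\frac r{Q|\fd|}\Big)=\sum_\fb W^*(\fb,r)\Pi_\fb(\bar x,\bar x').
\]
Since $W^*(\fb,r)=0$ for $|\fb|>Q_0$, we obtain
\begin{equation}\label{switch}
\mathscr K(x,x')=\sum_{|\fb|\le Q_0}\big(W^*(\fb,r)-W(\fb)\big)\Pi_\fb(\bar x,\bar x').
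\end{equation}

We claim that for $r\ll Q^2$ and $j\ge0$,
\begin{equation}\label{WW}
(r\partial_r)^j\big(W^*(\fb,r)-W(\fb)\big)\ll_j\frac{Q^\ep}{r/Q+|\fb|}.
\end{equation}
If $|\fb|>2r/Q$, this holds because $W^*$ vanishes and $W(\fb)\ll1/|\fb|$. Otherwise, use Mellin inversion and
\[
\sum_{\fb\mid\fd}\frac{|\fd|^{-w}}{\iota(\fd)}=\frac{|\fb|^{-w}}{\iota(\fb)}\,\zeta_F(1+w)\prod_{\fp\nmid\fb}\Big(1-\frac{|\fp|^{-1-w}}{|\fp|+1}\Big),
\]
and move to $\Re w=-1+\ep$. The residues at $w=0$ for $W$ and $W^*$ are equal, because $\omega(y)$ and $\omega(1/y)$ have the same integral against $dy/y$. The remaining integrals are $\ll(r/Q)^{-1+\ep}$. This proves \eqref{WW}.

Now apply a smooth partition of unity to \eqref{switch}, localizing to $|\sin(\beta_v(x)-\beta_v(x'))|\asymp\delta_v$ for each $v$. By \eqref{prod} there are $O(Q^\ep)$ pieces. On each piece $r\asymp H\delta$, where $\delta=\prod\delta_v$. A piece links only points in nearby boxes with sides $\delta_v$. So it suffices to bound its norm on a single box with sides $O(\delta_v)$.

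Separate $r$ from $\fb$ by Mellin inversion, using \eqref{WW}. By \eqref{prod}, the product of $r^{i\tau}$ and the cutoffs is $(h(x)h(x'))^{i\tau/2}$ times a function of the differences of the angles. The Fourier coefficients of this function have $\ell^1$ norm $(1+|\tau|)^{O(1)}$, so multiplying the entries by it increases the norm by at most this factor. By positivity of the $\Pi_\fb$, Lemma 5.2(i) and $\mathrm H(\gamma)$, the piece has norm
\[
\ll Q^\ep\max_{1\le Q'\le Q_0}\frac{H\delta+Q'^{\,2+\gamma}}{H\delta/Q+Q'}\ll Q^\ep(Q+Q_0^{1+\gamma}).\tag*{$\square$}
\]

The complementary lemma comes from a functional equation.

\medskip
\textbf{Lemma 5.4.} \emph{Let $Z\ge1$ and $N=ZQ^2$. Then}
\[
\Delta(Q,N)\ll N^{1+\ep}\Big(1+\sup_{1\le Q'\le Q}\frac{\Delta(Q',Q'^{\,2}/Z)}{Q'^{\,2}}\Big).
\]

\emph{Proof.} With $N$ fixed, the right side does not increase when $Q$ decreases. So we may assume that $Q/2<|\fa|\le Q$, and that $\sum\|\nu_\fa\|^2=1$. We may also assume that $h(x)\ge1/N$ for all $x$, since otherwise \eqref{count} leaves only one point. Put $N_1=Q^2/Z$. The points with $h(x)\le N^\ep N_1$ make an acceptable contribution by Lemma 5.2(ii). We must bound the contribution of the others.

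\emph{Step 1: an identity.} Let $\xi$ be the completed zeta function of $F$, and put
\[
\Theta(y)=\frac1{2\pi i}\int_{(2)}\xi(2s)y^{-s}ds=\sum_\ff\Theta_0(|\ff|^2y).
\]
Here $\Theta_0$ is positive, decreasing and of rapid decay. The completed Eisenstein series $\xi(2s)\sum_xh_g(x)^{-s}$ is invariant under $s\mapsto1-s$. Its only poles are at $1$ and $0$, with residues $\pm c_F$ independent of $g$ [GJ]. Apply this to the element $g'$ of \eqref{rescale}. With $e=|\fe(x,u)|$ and $m=|\fm|$, we get
\begin{equation}\label{poisson}
\sum_x\Big[\Theta\Big(\frac{h(x)e^2}N\Big)-\frac Nm\,\Theta\Big(\frac{h(x)e^2N}{m^2}\Big)\Big]=c_F\Big(\frac Nm-1\Big).
\end{equation}
Take $\fm=[\fa,\fa']$, multiply by $\nu_\fa(u)\overline{\nu_{\fa'}(u)}$, and sum over $u\in\PP(\OO/\fm)$ and over $\fa,\fa'$. By orthogonality, the right side becomes $O(N^{1+\ep})$.

\emph{Step 2: positivity.} For an ideal $\ff$, consider
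\begin{equation}\label{fibre}
\sum_{u:\ \fe(x,u)\mid\ff}\nu_\fa(u)\overline{\nu_{\fa'}(u)}.
\end{equation}
If some $\fp\mid\ff$ divides $\fa$ and $\fa'$ to different powers, this sum vanishes by the definition of the spaces $\mathscr H$. Otherwise $\fa=\fg\fb$ and $\fa'=\fg\fb'$, with $\fg\mid\ff^\infty$ and $(\fb\fb',\ff)=1$. Then \eqref{fibre} equals
\[
\sum_w\nu_{\fg\fb}(w,\bar x)\overline{\nu_{\fg\fb'}(w,\bar x)},
\]
where $w\in\PP(\OO/\fg)$ runs over the points congruent to $\bar x$ modulo $\fg/(\fg,\ff)$. So the sum of \eqref{fibre} over $\fa$ and $\fa'$ is a sum of squares. For $\ff=\OO$ it is $|\sum\nu_\fa(\bar x)|^2$.

Since $\Theta(he^2/N)=\sum_{\fe(x,u)\mid\ff}\Theta_0(h|\ff|^2/N)$, the first term in \eqref{poisson} contributes at least $\Theta_0(h(x)/N)|\sum\nu_\fa(\bar x)|^2$ for each $x$. When $h(x)>N^\ep N_1$ the second term is negligible, because $m\le Q^2$. It therefore suffices to bound the contribution to the left side of \eqref{poisson} of the points with $h(x)\asymp H$, for $1/N\le H\le N^\ep N_1$.

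\emph{Step 3: the points of small height.} The bracket in \eqref{poisson} equals
\[
\frac1{2\pi i}\int\xi(2s)\Big(\frac N{h(x)e^2}\Big)^s\Big[1-\Big(\frac Nm\Big)^{1-2s}\Big]ds.
\]
There is no pole at $s=\frac12$, so we may move the contour into the strip $0<\Re s<\frac12$. There we treat the two terms $(N/m)^z$, for $z=0$ and $z=1-2s$, separately. Insert the identity
\[
e^{-2s}=\sum_{\fe(x,u)\mid\ff\mid\fm}|\ff|^{-2s}\prod_{\fp\mid\fm/\ff}(1-|\fp|^{-2s}),
\]
and evaluate the sum over $u$ as in Step 2. Now $\ff\mid\fg$ and $\fm=\fg[\fb,\fb']$. The coefficient depends on $\fb$ and $\fb'$ only through $\rho([\fb,\fb'])$, where $\rho(\fb)=|\fb|^{-z}\prod_{\fp\mid\fb}(1-|\fp|^{-2s})$. By M\"obius inversion,
\[
\rho([\fb,\fb'])=\rho(\fb)\rho(\fb')\sum_{\fk\mid(\fb,\fb')}\rho^*(\fk).
\]
Here $\rho^*=\mu*(1/\rho)$ is holomorphic in the strip, and $\rho^*(\fk)\ll|\fk|^{\Re z+\ep}$ for $\Re s\ge\ep$.

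Fix $\ff$, $\fg$ and $\fk$, and put $k=|\fg\fk|\le Q$ and $y=H|\ff|^2k^2/N_1$. The variables $\fb$ and $\fb'$ are now separated. Since $Nk\ge Q^2$ and $\Re z\le1-2\Re s$, the whole coefficient, apart from $\xi(2s)$, is
\[
\ll N^\ep\Big(\frac N{H|\ff|^2}\Big)^{\Re s}\Big(\frac{Nk}{Q^2}\Big)^{1-2\Re s}=N^\ep\,\frac{Nk}{Q^2}\,y^{-\Re s}.
\]
For this piece, choose $\Re s=\ep$ if $y\le1$ and $\Re s=\frac12-\ep$ otherwise. Apply Cauchy--Schwarz in $x$ and $w$. Then apply Lemma 5.2(iii) for each $w$, with $\fc=\fg/\ff$. The piece is
\[
\ll N^\ep\,\frac{Nk^2}{Q^2}\min(1,y^{-1/2})\,\Delta\Big(\frac Qk,\frac{H|\ff|}k\Big)\sum_{\fg\fk\mid\fa}\|\nu_\fa\|^2.
\]
Now $H|\ff|/k=(yH/N_1)^{1/2}N_1/k^2$ and $H\le N^\ep N_1$. So Lemma 5.2(ii) gives
\[
\min(1,y^{-1/2})\,\Delta(Q/k,H|\ff|/k)\ll N^\ep\Delta(Q',Q'^{\,2}/Z),\qquad Q'=Q/k.
\]
Each $\fa$ occurs for $O(Q^\ep)$ triples $(\ff,\fg,\fk)$, and the lemma follows. \hfill$\square$

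\medskip
\emph{Proof of Proposition 5.1.} By Lemma 5.2(ii) and monotonicity, $\mathrm H(\gamma)$ follows from its special case $N=Q^{2+\gamma}$. Lemma 5.4 with $Z=Q^2$ gives $\mathrm H(2)$. If $\mathrm H(\gamma)$ holds, then Lemmas 5.3 and 5.4 with $Z=Q^{\gamma/(1+\gamma)}$ give $\mathrm H(\gamma/(1+\gamma))$. The iterates $2,\frac23,\frac25,\dots$ tend to zero. \hfill$\square$

\subsection{Proof of Theorem 1.4}

Fix a nonzero smooth function $W_\infty$ supported in $[1,2]^d$. For each $\sigma$, let $\phi_\sigma\in\sigma$ now denote the vector which is the normalized newvector at the finite places and equals $W_\infty$ in the archimedean Kirillov model. In that model the Lie algebra acts by differential operators whose coefficients are polynomial in the Casimir eigenvalues. So by (A2), any fixed derivative of $\phi_\sigma$ has norm $\ll T^{O(1)}Q^\ep$.

Given complex numbers $c_\sigma$, put $\phi=\sum c_\sigma\phi_\sigma=\sum_\fa\phi_\fa$, where the terms are grouped by conductor. Let $n(b)$ be the upper unipotent matrix with entry $b$. Parseval's identity for the Fourier expansion gives
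\begin{equation}\label{parseval}
\sum_{|\fm|\le N}\Big|\sum_\sigma c_\sigma\lambda_\sigma(\fm)\Big|^2\ll\int_{\substack{y\in F^\times\backslash\mathbf A^\times\\|y|\ge1/N}}\int_{F\backslash\mathbf A}|\phi(n(b)a(y))|^2\,db\,\frac{d^\times y}{|y|}.
\end{equation}
By Sobolev's inequality on $\mathrm{SO}(2)^d$, we may also integrate over right translates by $U_\infty$, provided that we replace $\phi$ by finitely many of its derivatives. We keep the same notation for these.

Write the finite part of $g$ as an upper triangular matrix times an element $k(g)\in U_{\rm fin}$, and put $\tilde\phi(g)=\phi(gk(g)^{-1})$. This is well defined and left $B(F)$-invariant, because $B(\widehat\OO)$ fixes every newvector. In Iwasawa coordinates, the enlarged integral is the integral of $|\tilde\phi|^2$ over the part of $B(F)\backslash G(\mathbf A)$ where $h_g((0:1))\le N$. Folding it back to $[G]$ gives
\[
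\int_{[G]}\ \sum_{h_g(x)\le N}\Big|\sum_\fa\phi_\fa(gk_x^{-1})\Big|^2dg,\qquad\text{where }(0:1)k_x=\bar x.
\]

For fixed $g$, the function $k\mapsto\phi_\fa(gk^{-1})$ is defined on $U_0(\fa)\backslash U_{\rm fin}=\PP(\OO/\fa)$. It lies in $\mathscr H_\fa$, because a newvector of conductor $\fa$ averages to zero over $U_0(\fa\fp^{-1})$ for each $\fp\mid\fa$. We may therefore apply Proposition 5.1 at each $g$. This bounds \eqref{parseval} by
\[
(QN)^\ep(Q^2+N)\sum_\fa\|\phi_\fa\|^2\ll T^{O(1)}(QN)^\ep(Q^2+N)\sum_\sigma|c_\sigma|^2.
\]
Theorem 1.4 follows by duality. \hfill$\square$

\section*{References}
\begin{itemize}
\setlength{\itemsep}{0pt}
\item[{[BB]}] V. Blomer and F. Brumley, \emph{On the Ramanujan conjecture over number fields}, Ann. of Math. 174
\item[{[BGG]}] T. Barnet-Lamb, T. Gee and D. Geraghty, \emph{The Sato--Tate conjecture for Hilbert modular forms}, J. Amer. Math. Soc. 24
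\item[{[BH]}] V. Blomer and G. Harcos, \emph{Twisted L-functions over number fields and Hilbert's eleventh problem}, Geom. Funct. Anal. 20
\item[{[Bl]}] D. Blasius, \emph{Hilbert modular forms and the Ramanujan conjecture}, Aspects Math. E37
\item[{[BT]}] A. Burungale and Y. Tian, \emph{Horizontal non-vanishing of Heegner points and toric periods}, Adv. Math. 362
\item[{[EMS]}] P. Elliott, C. Moreno and F. Shahidi, \emph{On the absolute value of Ramanujan's $\tau$-function}, Math. Ann. 266
\item[{[GJ]}] S. Gelbart and H. Jacquet, \emph{Forms of GL(2) from the analytic point of view}, Proc. Sympos. Pure Math. 33
\item[{[Ha]}] D. Hansen, \emph{Mordell--Weil growth for GL2-type abelian varieties over Hilbert class fields of CM fields}, arXiv:1005.4700
\item[{[HB]}] D. R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72
\item[{[HY]}] P. Humphries and L. Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451
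\item[{[Ich]}] A. Ichino, \emph{Trilinear forms and the central values of triple product L-functions}, Duke Math. J. 145
\item[{[IK]}] H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS Colloquium Publications 53
\item[{[J]}] H. Jacquet, \emph{Automorphic Forms on GL(2), Part II}, Lecture Notes in Math. 278
\item[{[Liu]}] B. Liu, \emph{Zero-free half-planes for Hecke L-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835
\item[{[Mi]}] P. Michel, \emph{The subconvexity problem for Rankin--Selberg L-functions and equidistribution of Heegner points}, Ann. of Math. 160
\item[{[MV1]}] P. Michel and A. Venkatesh, \emph{Heegner points and non-vanishing of Rankin/Selberg L-functions}, Clay Math. Proc. 7
\item[{[MV2]}] P. Michel and A. Venkatesh, \emph{The subconvexity problem for $\mathrm{GL}_2$}, Publ. Math. IH\'ES 111
\item[{[O]}] OpenAI, \emph{The Quasi-Riemann Hypothesis: a zero-free half-plane $\Re s>7/8$}, preprint, 2026
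\item[{[Te1]}] N. Templier, \emph{A nonsplit sum of coefficients of modular forms}, Duke Math. J. 157
\item[{[Te2]}] N. Templier, \emph{Sur le rang des courbes elliptiques sur les corps de classes de Hilbert}, Compositio Math. 147
\item[{[Ya]}] L. Yang, \emph{Relative trace formula and twisted L-functions: the Burgess bound}, arXiv:2305.10719
\item[{[Yo]}] M. Young, \emph{The large sieve for self-dual Eisenstein series of varying levels}, Algebra Number Theory 19
\item[{[YZZ]}] X. Yuan, S. Zhang and W. Zhang, \emph{The Gross--Zagier Formula on Shimura Curves}, Ann. of Math. Studies 184
\end{itemize}

\end{document}
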